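\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,booktabs}
\usepackage[colorlinks]{hyperref}

\newtheorem{defin}{Definition}[section]
\newtheorem{theorem}[defin]{Theorem}
\newtheorem{lemma}[defin]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[Lowering the leading term of the Weil-Oesterl\'e bounds]{Lowering the leading term of Ihara's bound and of the higher order Weil-Oesterl\'e bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For large $q$, Ihara's bound on the number of points of a curve of genus $g\geq q/2$ over $\F_q$ is equivalent to $\sqrt{2+q/g}\;g\sqrt q$. Its recent refinement by Hallouin, Moustrou and Perret has the same leading term. We lower this leading term by means of auxiliary sections on powers of the curve. Over prime fields and over fields of order $2^{2s+1}$, we show that the term $q/g$ can be removed, and over the latter the resulting constant $\sqrt2$ is optimal. Over all large fields whose order is not an odd power of $2$, we replace $\sqrt2$ by a smaller constant as soon as $g\geq q^{1+\eps}$. We then treat every order: inside its range, a Weil-Oesterl\'e bound is too large by a constant factor, unless the field and the order are those of a Hermitian, Suzuki or Ree curve.
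\end{abstract}

\maketitle

\section*{Introduction}

Let $q$ be a power of a prime $p$, and let $N_q(g)$ be the largest number of rational points of an absolutely irreducible smooth projective curve of genus $g$ over $\F_q$. Weil's inequality reads $N_q(g)\leq q+1+2g\sqrt q$, and Serre showed that $2\sqrt q$ may be replaced by its integer part \cite{Serre}. Ihara \cite{Ihara} proved that
\[
N_q(g)\leq q+1+g\alpha,\qquad \alpha=\frac{\sqrt{1+8q+4(q^2-q)/g}-1}{2}.
\]
The bounds of Weil and Ihara are the cases $n=1$ and $n=2$ of the {\bf\em Weil-Oesterl\'e bounds} of order $n$, which follow from the explicit formul\ae\ \cite{Serre} or from the Hodge index theorem on the square of the curve \cite{HP}. The best order is $2$ in the {\bf\em Ihara range}
\[
g_2=\frac{\sqrt q(\sqrt q-1)}{2}\leq g\leq g_3=\frac{\sqrt q(q-1)}{\sqrt2}.
\]

The closest earlier work is that of Hallouin, Moustrou and Perret \cite{HMP}. Using the integrality of the Frobenius eigenvalues, they prove for $g\geq g_2$ that
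\begin{equation}\label{eq:HMP}
N_q(g)\leq q+1+g\alpha-g\,\frac{(\alpha-\lfloor\alpha\rfloor)(\lceil\alpha\rceil-\alpha)}{2\lceil\alpha\rceil}.
\end{equation}
Howe and Lauter \cite{HL03,HL12} had lowered the bounds for many individual couples $(q,g)$, and the curves that attain Ihara's bound are studied in \cite{AHM}. The gain in \eqref{eq:HMP} is $O(g/\sqrt q)$. Thus, in the Ihara range, Ihara's bound and \eqref{eq:HMP} are both
\begin{equation}\label{eq:lead}
\bigl(1+O(q^{-1/2})\bigr)\sqrt{2+q/g}\;g\sqrt q.
\end{equation}

Our main result, Theorem~\ref{thm:main}, gives gains of order $g\sqrt q$. First, when $q\to\infty$ through primes or through odd powers of $2$,
\[
N_q(g)\leq\bigl(\sqrt2+o(1)\bigr)\,g\sqrt q\qquad\text{uniformly for } g\geq g_2,
\]
and there is a version of this for every non-square $q$. For odd powers of $2$ the constant is optimal, and $N_q(g)\sim g\sqrt{2q}$ for a set of genera spread over the whole Ihara range. Second, for every $\gamma>1$ there is $\eta>0$ such that
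\[
N_q(g)\leq\bigl(\sqrt2-\eta\bigr)\,g\sqrt q\qquad\text{for } g\geq q^\gamma,
\]
for all large $q$, square or not, other than the odd powers of $2$.

Theorem~\ref{thm:higher} extends the second statement to all orders. For $g=q^\gamma$ with $n/2<\gamma<(n+1)/2$, the Weil-Oesterl\'e bound can be lowered by a constant factor, with exactly three families of exceptions: $n=1$ and $q$ a square, $n=2$ and $q$ an odd power of $2$, $n=4$ and $q$ an odd power of $3$. All these statements concern large $q$. They do not supersede \eqref{eq:HMP} for small fields, nor for certain genera $g=q^{1+o(1)}$ described in Section~\ref{sec:limits}.

Section~\ref{sec:back} recalls the size of the Weil-Oesterl\'e bounds and the curves responsible for the exceptions. In Section~\ref{sec:trees} we attach an upper bound for $N_q(g)$ to every weighted tree. A tree with $k$ leaves describes a configuration of Frobenius graphs in the $k$-th power of the curve, and paths give back the Weil-Oesterl\'e constants. Sections~\ref{sec:Ihara} and~\ref{sec:higher} use trees with branch points to do better.

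The method belongs to the family initiated by Stepanov and Bombieri \cite{Bom}, see also \cite{SV} and, for the use of several Frobenius maps, \cite{AB}. Auxiliary sections with a weighted order of vanishing on a product of curves come from Diophantine approximation \cite{Dyson,Roth,Vojta}. The characteristic enters through syzygies of powers of linear forms, studied for three forms by Han and Monsky \cite{Han,Monsky}.

\section{Weil-Oesterl\'e bounds for large $q$ and Deligne-Lusztig curves}\label{sec:back}

For $n\geq1$ we put
\[
\theta_n=2\cos\frac{\pi}{n+2},\qquad \kappa_n=\frac{2}{\theta_n},
\]
so that $\kappa_1=2$, $\kappa_2=\sqrt2$, $\kappa_3=\sqrt5-1$ and $\kappa_4=2/\sqrt3$. Let $q\to\infty$ and $g=q^{\gamma+o(1)}$ with $n/2<\gamma<(n+1)/2$. By Oesterl\'e's formula \cite[Chapter VI]{Serre}, the best Weil-Oesterl\'e bound is then the one of order $n$, and it equals $(\kappa_n+o(1))\,g\sqrt q$.

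We call $(q,n)$ \emph{exceptional} if it appears in the following table.
\begin{center}
\begin{tabular}{clll}
\toprule
$n$ & $q$ & curve & genus\\
\midrule
$1$ & a square & Hermitian & $(q-\sqrt q)/2$\\
$2$ & $2q_0^2$, with $q_0$ a power of $2$ & Suzuki & $q_0(q-1)$\\
$4$ & $3q_0^2$, with $q_0$ a power of $3$ & Ree & $\frac32q_0(q-1)(q+q_0+1)$\\
\bottomrule
\end{tabular}
\end{center}
For $q>3$, each of these curves has $q^{1+n/2}+1$ rational points and a group of $\F_q$-automorphisms of order $q^{1+n/2}$, see \cite{Hansen} and \cite[Chapter 12]{HKT}. Its genus is equivalent to $q^{(n+1)/2}/\kappa_n$.

\begin{lemma}\label{lem:DL}
\begin{enumerate}
\item[(a)] The couple $(q,n)$ is exceptional if and only if $\theta_n/\sqrt q$ is rational.
\item[(b)] Let $n/2<\gamma<(n+1)/2$, and let $q\to\infty$ through powers of a fixed prime, with $(q,n)$ exceptional. There are curves over $\F_q$ of genus $g=q^{\gamma+o(1)}$ with at least $(\kappa_n-o(1))\,g\sqrt q$ rational points.
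\item[(c)] Let $q\geq8$ be an odd power of $2$ and $1\leq2^u\leq q$. There is a curve over $\F_q$ of genus $g=(2^u-1)\sqrt{q/2}$ with $q+1+g\sqrt{2q}$ rational points.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $\theta_n/\sqrt q$ is rational, then the algebraic integer $\theta_n^2\in[1,4)$ is $1$, $2$ or $3$. So $n$ is $1$, $2$ or $4$, and $q/\theta_n^2$ is a rational square. The converse is clear.

(b) Take the quotient of the curve in the table by a $p$-group whose order $s$ is within a factor $p$ of $q^{(n+1)/2-\gamma}$. It has at least $q^{1+n/2}/s$ rational points. Its genus is at most $(1+o(1))q^{(n+1)/2}/(\kappa_ns)$ by the Hurwitz formula, and at least a constant times $q^\gamma$ by Weil's bound.

(c) The Suzuki curve has equation $y^q-y=x^{q_0}(x^q-x)$, and all its Frobenius eigenvalues satisfy $\omega+\overline\omega=-\sqrt{2q}$ \cite{Hansen}. Take its quotient by a subgroup of index $2^u$ of the translations $y\mapsto y+b$, $b\in\F_q$. This cover of the $x$-line is totally ramified at infinity and totally split over $\F_q$, so it has $2^uq+1$ rational points. Its eigenvalues are among those of the Suzuki curve, so this number is also $q+1+g\sqrt{2q}$.
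\end{proof}

\section{Bounds attached to weighted trees}\label{sec:trees}

From now on $K$ is an algebraic closure of $\F_q$, and $x_+=\max(x,0)$.

\subsection{A local inequality}

\begin{defin}
Let $d\geq2$ and $M\in\N$. A vector $(b_1,\dots,b_d)\in\N^d$ is \emph{$M$-free} if there are distinct $a_1,\dots,a_d\in K$ for which the only relation
\[
f_1+\dots+f_d=0,\qquad f_i\in(t-a_i)^{b_i}K[t],\quad \deg f_i<M,
\]
is the trivial one. For $c\in\R_{\geq0}^d$, we let $\sigma_p(c)$ be the supremum of $M/Q$, over all powers $Q$ of $p$ and all $M$-free vectors with $b_i\leq Qc_i$ for every $i$.
\end{defin}

The function $\sigma_p$ is nondecreasing in each variable. Counting dimensions, an $M$-free vector satisfies $\sum(M-b_i)_+\leq M$, and in particular $M\leq b_1+b_2$. With $|c|=\sum c_i$, we get
\begin{equation}\label{eq:dim}
\sigma_p(c)\leq|c|,\qquad \sum_i(\sigma_p(c)-c_i)_+\leq\sigma_p(c).
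\end{equation}
As $(b_1,b_2)$ is $(b_1+b_2)$-free, we also have
\begin{equation}\label{eq:two}
\sigma_p(c_1,c_2)=c_1+c_2.
\end{equation}

In $K[U_1,\dots,U_d]$, let $I$ be the ideal generated by the differences of the variables, and $I_i$ the ideal generated by the differences not involving $U_i$. For $c_i>0$, define a valuation $\nu_i$ by
\[
\nu_i(G)\geq\mu\iff G\in\sum_{r/c_i+s\geq\mu}U_i^r\,I_i^s.
\]
For any $l\neq i$, it is the monomial valuation that gives weight $1/c_i$ to $U_i$, weight $0$ to $U_l$, and weight $1$ to the $U_{l'}-U_l$ with $l'\neq i,l$.

For $d=3$ the next lemma is a relative of Dyson's lemma \cite{Dyson}. Its proof moves the vanishing conditions at the cost of a small loss of multiplicity, an idea familiar from \cite{EKL}.

\begin{lemma}\label{lem:local}
Let $m,j\in\N$ and $\ell\geq0$. Let $G\in I^m$ be a nonzero homogeneous polynomial of degree at most $m+j$, such that $\nu_i(G)\geq m-\ell$ whenever $c_i>0$. Then
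\[
j+|c|\,\ell\geq\bigl(\sigma_p(c)-12|c|^{1+1/d}\bigr)\,m.
\]
\end{lemma}

\begin{proof}
It is enough to treat $\ell=0$: apply this case to $G^r\prod U_i^{\lceil rc_i\ell\rceil}$ and let $r\to\infty$. If $d=2$, then $G$ is divisible by $(U_1-U_2)^mU_1^{\lceil c_1m\rceil}U_2^{\lceil c_2m\rceil}$, and we are done. So let $d\geq3$, and put $\eta=3|c|^{1/d}$. By \eqref{eq:dim} we may assume $m>0$, $0<\eta<1$ and $j\leq|c|m$. In particular $j\leq\eta m$. Fix $Q$, $M$, $b_i$, $a_i$ as in the definition of $\sigma_p(c)$, with $a_1=0$. We must show that
\begin{equation}\label{eq:goal}
j+4\eta|c|m\geq Mm/Q.
\end{equation}

The linear form $h(U)=\sum_iU_i/\prod_{l\neq i}(a_i-a_l)$ has nonzero coefficients, and since $d\geq3$ it vanishes at $(1,\dots,1)$ and at $a=(a_1,\dots,a_d)$. Consider the affine space
\[
A=\{x\in K^d:\ x_1=0,\ h(x)=1\}.
\]
It has dimension $d-2$ and is stable under translation by multiples of $a$. The ideal $I_i$ cuts out a single reduced point $p_i$ of $A$. Given affine functions $s_1,\dots,s_d$ on $A$, say that a polynomial $\Theta(t,x)$ on $K\times A$ has \emph{order $\mu$ along $(s_i)$} if, whenever $c_i>0$ and $r\in\N$, the coefficient of $u^r$ in $\Theta(s_i(x)+u,x)$ vanishes at $p_i$ to order at least $\mu-r/c_i$. The polynomial
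\[
\Psi(t,x)=G(x_1-t,\dots,x_d-t)
\]
is nonzero, has degree at most $j$ in $t$ and at most $m+j$ in $x$, and has order $m$ along $(x_i)$. Put
\[
j_1=j+\lfloor\eta|c|m\rfloor,\qquad m_1=m+j+\lfloor\eta m\rfloor,\qquad \mu=m-\lfloor\eta m\rfloor,
\]
and let $\cS$ be the space of polynomials of degree at most $j_1$ in $t$ and $m_1$ in $x$.

\smallskip
\emph{Step 1: some nonzero $\Theta\in\cS$ has order $\mu$ along the constants $(a_i)$.}
Let $\cS_0\subset\cS$ be the space of products of $\Psi$ by polynomials of degree at most $\lfloor\eta|c|m\rfloor$ in $t$ and $\lfloor\eta m\rfloor$ in $x$. Its elements have order $m$ along $(x_i)$, and
\[
\frac{\dim\cS_0}{\dim\cS}=\frac{\lfloor\eta|c|m\rfloor+1}{j_1+1}\prod_{r=1}^{d-2}\frac{\lfloor\eta m\rfloor+r}{m_1+r}\geq\frac\eta2\Bigl(\frac\eta3\Bigr)^{d-2}.
\]
Therefore
\begin{equation}\label{eq:minor}
\eta m\dim\cS_0\geq\tfrac92|c|m\dim\cS>j_1\dim\cS.
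\end{equation}

Let $\tau$ be an indeterminate. Having order $\mu$ along $(x_i+\tau a_i)$ is a linear system on $\cS$ whose entries are polynomials in $\tau$ of degree at most $j_1$. Its minors of size $\dim\cS$ thus have degree at most $j_1\dim\cS$.

On the other hand, $\Theta(t,x)\mapsto\Theta(t,x+\tau a)$ is an automorphism of the $K[\tau]$-module $\cS[\tau]$. For $\Theta\in\cS_0$, the coefficient of $u^r$ in $\Theta(x_i+\tau a_i+u,\,x+\tau a)$ vanishes at $(x,\tau)=(p_i,0)$ to order at least $m-r/c_i$. Hence $\Theta(t,x+\tau a)$ solves the system modulo $\tau^{\lfloor\eta m\rfloor+1}$. It follows that the same minors vanish at $\tau=0$ to order at least $\eta m\dim\cS_0$. By \eqref{eq:minor} they are zero, and the system has a nonzero solution $\Theta_\tau$ over $K(\tau)$.

Now $\Theta_\tau(\tau t,x)$ has order $\mu$ along $(a_i+x_i/\tau)$. Multiply it by a power of $\tau$ so that it is regular and nonzero at $\tau=\infty$. Its value there is the required $\Theta$.

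\smallskip
\emph{Step 2: the syzygy bundle.}
Homogenize $\Theta$ by means of $h$ to a form $\sum_\beta\psi_\beta(t)U^\beta$ of degree $m_1$ in the differences $U_i-U_1$. For $c_i>0$, the coefficient of $(t-a_i)^r$ in this form has $I_i$-adic order at least $\mu-r/c_i$, so its degree in $U_i$ is at most $m_1-\mu+r/c_i$. In other words, $\psi_\beta$ vanishes at $a_i$ to order at least $c_i(\beta_i-m_1+\mu)$. Put
\[
\Xi=\prod_i(t-a_i)^{b_i(m_1-\mu)}\sum_\beta\psi_\beta(t)^Q\,U^\beta.
\]
This is again a nonzero form of degree $m_1$ in the differences of the $U_i$. Its coefficient of $U^\beta$ is divisible by $\prod(t-a_i)^{b_i\beta_i}$, and its degree $D$ in $t$ satisfies
\[
D\leq Qj_1+Q|c|(m_1-\mu)\leq Q\,(j+4\eta|c|m).
\]
On the projective $t$-line, let $\mathcal V=\bigoplus_i\cO(-b_i[a_i])\,U_i$, and let $\mathcal W$ be the kernel of the map $\mathcal V\to\cO$ sending each $U_i$ to $1$. Then $\Xi$ is a section of $(\Sym^{m_1}\mathcal V)(D)$. It lies in the subbundle $(\Sym^{m_1}\mathcal W)(D)$, because the differences span the generic fibre of $\mathcal W$. Freeness says that $H^0(\mathcal W(M-1))=0$, so $\mathcal W$ is a direct sum of line bundles of degrees at most $-M$. Hence $D\geq Mm_1\geq Mm$, which gives \eqref{eq:goal}.
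\end{proof}

\subsection{The general bound}

A \emph{weighted tree} is a finite tree $T$ with at least one edge, together with a positive real number $\rho_v$ for each vertex $v$. We denote by $\lambda(v)$ the vector of the ratios $\rho_w/\rho_v$, where $w$ runs through the neighbours of $v$, with an additional coordinate $0$ when $v$ is a leaf. We put
\[
S_q(\lambda)=\sqrt q\;\sigma_p\bigl(\lambda/\sqrt q\bigr).
\]

\begin{theorem}\label{thm:tree}
Let $T$ be a weighted tree with $k$ leaves and $E$ edges, and let $\eps>0$. There is a constant $C$, depending only on these data, with the following property. If $q\geq C$ and $\theta\geq1$ are such that $S_q(\lambda(v))\geq\theta$ for every vertex $v$, then
\[
N_q(g)\leq\Bigl(\frac2\theta+\eps\Bigr)g\sqrt q\qquad\text{for all } g\geq C\,q^{E/(2k-2)}.
\]
\end{theorem}

For example, take the path with vertices $0,\dots,n$ and weights $\rho_u=\sin\frac{(u+1)\pi}{n+2}$. By \eqref{eq:two} we may choose $\theta=\theta_n$, and we recover the constant $\kappa_n$ for $g\geq Cq^{n/2}$.

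\begin{proof}
Let $X$ be a curve of genus $g$ over $\F_q$ with $N\geq1$ rational points. We view it over $K$, with its Frobenius endomorphism $F$. To each vertex we attach a curve in $X^k$, and we construct a section vanishing to high order along all these curves. Along the curve where the order is least, Lemma~\ref{lem:local} will force the leading coefficient to vanish strongly at the rational points.

Implied constants depend only on the weighted tree. We fix a small number $\delta\in(0,\frac1{2k}]$, and put $\psi_n=1+\delta+\dots+\delta^n\in[1,2]$. We assume $q$ large in terms of $\delta$ and of the weighted tree, and in particular $\sqrt q\geq2\max\rho_v/\min\rho_v$.

\smallskip
\emph{Step 1: curves and indices.}
Label the factors of $X^k$ by the leaves, choose a leaf $o$, and put $|v|=\dist(o,v)$. For a vertex $v$ and a leaf $i$, let
\[
e_i(v)=\tfrac12\bigl(|v|+|i|-\dist(v,i)\bigr)
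\]
be the length of the common part of the paths from $o$ to $v$ and to $i$. As $e_o(v)=0$, the curve $C_v=\{(F^{e_i(v)}x)_i:\ x\in X\}$ is isomorphic to $X$. It contains $(P,\dots,P)$ for every $P\in X(\F_q)$.

Fix $v$ and write $e_i=e_i(v)$. Say that a vertex is \emph{beyond} $w$ if the path joining it to $v$ contains $w$. For distinct leaves $i,l$, let $w_v(i,l)$ be the vertex closest to $v$ on the path from $i$ to $l$, and put
\[
\omega_v(i,l)=\frac{q^{(n-|v|)/2}\,\psi_n}{\rho_w},\qquad\text{where } w=w_v(i,l),\quad n=\dist(v,w).
\]
Order the leaves so that $o$ comes first and $e_i$ is nondecreasing. For $i\neq o$, let $w(i)$ be the last vertex, on the path from $v$ to $i$, beyond which there is a leaf smaller than $i$. Let $\pi(i)$ be the smallest leaf beyond $w(i)$, and let $n_i=\dist(v,w(i))$. Then $w(i)=w_v(i,\pi(i))$, and for every vertex $w$,
\begin{equation}\label{eq:beyond}
\text{$w(i)$ is beyond $w$}\iff\text{$i$ is a leaf beyond $w$, but not the smallest one.}
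\end{equation}
By \eqref{eq:beyond}, an edge lying on $r$ of the paths from $v$ to the leaves lies on $r-1$ of the paths from $v$ to the $w(i)$. Hence
\begin{equation}\label{eq:edges}
\sum_i\dist(v,i)=E+\sum_{i\neq o}n_i.
\end{equation}

For $i\neq o$, let $D_i\subset X^k$ be the divisor $x_i=F^{e_i-e_{\pi(i)}}(x_{\pi(i)})$. These $k-1$ smooth divisors meet transversally along $C_v$. Each $D_i$ is a pull-back of the diagonal of $X^2$, so $\cO(-D_i)$ has degree $(2g-2)q^{e_i}$ on $C_v$. An \emph{exponent} is a vector $\beta=(\beta_i)_{i\neq o}$ with $\beta_i\in q^{e_i}\N$. Its \emph{weight} is $\sum\beta_i\,\omega_v(i,\pi(i))$, and we put $|\beta|=\sum\beta_i$ and $D^\beta=\sum\beta_iq^{-e_i}D_i$.

Let $\mathcal I_v(\mu)$ be the sum of the ideal sheaves $\cO(-D^\beta)$ over the exponents of weight at least $\mu$. By transversality, the graded piece of weight $\mu$ of this filtration is the direct sum of the $\cO(-D^\beta)|_{C_v}$ over the exponents of weight $\mu$. For a nonzero section $\Phi$ of a line bundle $L$, let $\ind_v(\Phi)$ be the largest $\mu$ such that $\Phi$ is a section of $\mathcal I_v(\mu)L$.

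\smallskip
\emph{Step 2: the auxiliary section.}
Let $\mu_0$ be large in terms of all the other data. Let $L$ be the exterior product of line bundles $L_i$ on $X$ of degrees $\lfloor\delta^{E+1}g\mu_0q^{-|i|/2}\rfloor$. By Riemann-Roch,
\[
h^0(L)\geq\tfrac12\bigl(\delta^{E+1}g\mu_0\bigr)^k\,q^{-\sum|i|/2}.
\]
Since $2e_i\leq|v|+|i|$, we have
\begin{equation}\label{eq:deg}
\deg L(-D^\beta)|_{C_v}\leq k\,\delta^{E+1}g\mu_0\,q^{|v|/2}+2g|\beta|.
\end{equation}
For $\beta$ of weight less than $\mu_0$, this line bundle thus has $O(g\mu_0q^{|v|/2})$ independent sections. The number of such exponents is $O\bigl(\mu_0^{k-1}\prod_{i\neq o}q^{(|v|-n_i)/2-e_i}\bigr)$. By \eqref{eq:edges},
\[
k|v|-\sum_{i\neq o}n_i-2\sum_ie_i=E-\sum_i|i|.
\]
So the inequality $\ind_v(\Phi)\geq\mu_0$ amounts to $O\bigl(g\mu_0^k\,q^{(E-\sum|i|)/2}\bigr)$ linear conditions. As $g^{k-1}\geq C^{k-1}q^{E/2}$, for $C$ large there is a nonzero $\Phi\in H^0(L)$ satisfying these conditions at all the vertices.

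\smallskip
\emph{Step 3: a leading form.}
From now on, $v$ is a vertex at which $\mu=\ind_v(\Phi)\geq\mu_0$ is least. For some exponent $\beta$ of weight $\mu$, the section $\Phi$ has a nonzero component $\phi\in H^0(C_v,L(-D^\beta))$. Let $P$ be a rational point at which the order $j$ of $\phi$ is least. By \eqref{eq:deg},
\begin{equation}\label{eq:count}
Nj\leq k\,\delta^{E+1}g\mu\,q^{|v|/2}+2g|\beta|.
\end{equation}

Let $z$ be a local parameter at $P$ defined over $\F_q$, so that $z\circ F=z^q$, and let $z_i$ be its copy on the $i$-th factor. Write $z_i=Z_i^{q^{e_i}}$ and $y_i=Z_i-Z_{\pi(i)}$. At $(P,\dots,P)$, the divisor $D_i$ has equation $y_i^{q^{e_i}}$. Trivialize $L$ and expand $\Phi$ in $K[[(Z_i)_i]]=K[[Z_o,(y_i)_i]]$. Only exponents of weight at least $\mu$ occur, and the coefficient of $y^\beta$ has order $j$ in $Z_o$.

Group the leaves into \emph{branches} $B_1,\dots,B_d$ according to the components of $T\setminus\{v\}$, with $\{v\}$ as an additional branch if $v$ is a leaf. Thus $2\leq d\leq k$, and the branches label the coordinates of $c=\lambda(v)/\sqrt q$. Let $U_a$ be the variable $Z_i$ of the smallest leaf of $B_a$. The $y_i$ with $n_i=0$ are the nonzero differences $U_a-Z_o$. Call the other $y_i$ \emph{inner}. Together with $U_1,\dots,U_d$, they form a system of coordinates. Put
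\[
\omega=\frac{q^{-|v|/2}}{\rho_v},\qquad s_i=\frac{q^{n_i/2}\rho_v}{\rho_{w(i)}},\qquad m=\sum_{n_i=0}\beta_i,\qquad H_a=\sum_{i\in B_a,\ n_i\geq1}\beta_is_i\delta^{n_i},
\]
and $H=\sum_aH_a$. Then
\begin{equation}\label{eq:mu}
\mu/\omega=m+\sum_{n_i\geq1}\beta_is_i\psi_{n_i}.
\end{equation}
Let $\Phi_\beta\in K[[U_1,\dots,U_d]]$ be the coefficient of $\prod_{n_i\geq1}y_i^{\beta_i}$ in $\Phi$, and let $G$ be its homogeneous part of lowest degree. By the above, $G$ is nonzero, $G\in I^m$ and $\deg G\leq m+j$.

\smallskip
\emph{Step 4: the neighbours of $v$.}
Let $v'$ be a neighbour of $v$, and $B_a$ the corresponding branch. We claim that
\begin{equation}\label{eq:nb}
(1+\delta)\,\nu_a(G)\geq m+H_a-\delta H.
\end{equation}
Choose $b\neq a$. Let $\nu'$ be the monomial valuation on $K[[(Z_i)_i]]$ with the following coordinates and weights:
\[
\begin{array}{ll}
U_b & 0,\\
U_{b'}-U_b\quad(b'\neq a,b) & 1+\delta,\\
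U_a-U_b^q & 1/c_a=\sqrt q\,\rho_v/\rho_{v'},\\
y_i\text{ inner},\ i\in B_a & s_i\psi_{n_i-1},\\
y_i\text{ inner},\ i\notin B_a & s_i\psi_{n_i+1}.
\end{array}
\]
Put $Y_i=Z_i$ for $i\in B_a$, and $Y_i=Z_i^q$ otherwise. Let us check that, for distinct leaves $i,l$,
\begin{equation}\label{eq:Y}
\nu'(Y_i-Y_l)\geq\frac{q^{(n'+1)/2}\psi_{n'}\,\rho_v}{\rho_{w'}},\qquad\text{where } w'=w_{v'}(i,l),\quad n'=\dist(v',w').
\end{equation}
Write $w=w_v(i,l)$ and $n=\dist(v,w)$. By \eqref{eq:beyond}, iterating $\pi$ expresses $Z_i-Z_l$ as a linear combination of the $y_{i'}$ with $w(i')$ beyond $w$. If $i$ and $l$ are in the same branch, these $y_{i'}$ are inner coordinates of that branch, with $n_{i'}\geq n$ and $s_{i'}\geq q^{n/2}\rho_v/\rho_w$. There are three cases.

$\bullet$ If $i,l\in B_a$, then $w'=w$ and $n'=n-1$. We get $\nu'(Z_i-Z_l)\geq q^{n/2}\psi_{n-1}\rho_v/\rho_w$, which is \eqref{eq:Y}.

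$\bullet$ If $i,l\notin B_a$, then $w'=w$ and $n'=n+1$. We get $\nu'(Z_i-Z_l)\geq q^{n/2}\psi_{n+1}\rho_v/\rho_w$. This also holds when the two branches differ, that is when $n=0$, by passing through the variables $U$ of these branches. Now \eqref{eq:Y} follows from $Y_i-Y_l=(Z_i-Z_l)^q$.

$\bullet$ If $i\in B_a$ and $l\notin B_a$, then $w'=v'$ and $n'=0$. In
\[
Y_i-Y_l=(Z_i-U_a)+(U_a-U_b^q)+(U_b-Z_l)^q,
\]
the first two terms have valuation at least $1/c_a$, and the third at least $q\geq1/c_a$. This is \eqref{eq:Y}.

Let $\varsigma=1$ if $|v'|>|v|$, and $\varsigma=0$ otherwise. Then $e_i(v')=e_i+\varsigma$ for $i\in B_a$, and $e_i(v')=e_i+\varsigma-1$ for $i\notin B_a$. So $Y_i$ is the $q^\varsigma$-th power of the variable that plays the role of $Z_i$ at $v'$. Moreover the right-hand side of \eqref{eq:Y} equals $q^\varsigma\omega_{v'}(i,l)/\omega$. Hence $\nu'\geq\mu/\omega$ on the generators of $\mathcal I_{v'}(\mu)$. As $\ind_{v'}(\Phi)\geq\mu$, we obtain $\nu'(\Phi)\geq\mu/\omega$. By \eqref{eq:mu},
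\[
\nu'(\Phi_\beta)\geq m+H_a-\delta(H-H_a).
\]
Passing to the part of lowest degree replaces the coordinate $U_a-U_b^q$ by $U_a$, and \eqref{eq:nb} follows.

\smallskip
\emph{Step 5: conclusion.}
Put $J=j\sqrt q$. We first show that
\begin{equation}\label{eq:H}
H=O(m+J).
\end{equation}
If $H>0$, choose $a$ with $H_a\geq H/k$. The branch $B_a$ has an inner coordinate, so it corresponds to a neighbour of $v$. Write $G=U_a^rG_1$ with $G_1$ prime to $U_a$. Then $G_1\in I^m$, so $r\leq j$ and $\nu_a(G)\leq j/c_a+m+j$. With \eqref{eq:nb} and $\delta\leq1/(2k)$, this gives \eqref{eq:H}.

By \eqref{eq:nb}, Lemma~\ref{lem:local} applies to $G$ with $\ell=\delta(m+H)$. It yields
\[
J+O\bigl(\delta(m+H)\bigr)\geq\bigl(\theta-O(q^{-1/(2k)})\bigr)m.
\]
For $\delta$ small and $q$ large, we deduce from this and \eqref{eq:H} that
\[
m\leq\bigl(1/\theta+O(\delta)\bigr)J,\qquad H=O(J).
\]
Next, $\sum_{n_i\geq1}\beta_is_i\leq\delta^{-E}H$. So \eqref{eq:mu} gives $\mu q^{|v|/2}=O(\delta^{-E}J)$, and in particular $j>0$. We also get $|\beta|-m=O(\delta^{-E}J/\sqrt q)=O(\delta J)$. Inserting these estimates in \eqref{eq:count} and dividing by $j$, we find
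\[
N\leq\bigl(2/\theta+O(\delta)\bigr)g\sqrt q.
\]
It remains to choose $\delta$ small in terms of $\eps$.
\end{proof}

\section{Lowering Ihara's bound}\label{sec:Ihara}

\subsection{Getting free vectors}

To use Theorem~\ref{thm:tree} we need lower bounds for $S_q$. In characteristic zero, counting dimensions gives the only obstruction to freeness \cite{GS}. In characteristic $p$ this remains true in some special degrees. For $d=3$ it is a case of Han's theorem \cite{Han,Monsky}, and we include a direct proof.

\begin{lemma}\label{lem:free}
Let $M=bp^e$ with integers $1\leq b\leq p$ and $e\geq0$. If $0\leq b_i\leq M$ and $\sum(M-b_i)\leq M$, then $(b_1,\dots,b_d)$ is $M$-free.
\end{lemma}

\begin{proof}
View the polynomials of degree less than $M$ as binary forms of degree $M-1$. For $a\in K\cup\{\infty\}$, let $V(a,y)$ be the $y$-dimensional space of those that vanish at $a$ to order at least $M-y$.

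We first show that three such spaces, at distinct points and with $y+y'+y''=M$, are in direct sum. We may take the points to be $0,\infty,1$. The first two spaces are spanned by the $t^l$ with $l$ in $\Lambda=[M-y,M)\cup[0,y')$. Taking Taylor coefficients at $1$, we need the integer
\[
\det\binom li_{l\in\Lambda,\ 0\leq i<y+y'}=\frac{\prod_{l<l'}(l'-l)}{\prod_{i<i'}(i'-i)}
\]
to be prime to $p$. If $p^u$ divides $M$, then $\Lambda$ is congruent modulo $p^u$ to the interval $[-y,y')$, so the two products have equally many factors divisible by $p^u$. Otherwise $p^u\geq M$, and they have none. The determinant is thus prime to $p$.

Now put $y_i=M-b_i$ and $Y=y_1+\dots+y_s$. We show by induction on $s$ that, for suitable distinct $a_i\in K$, the sum $W=V(a_1,y_1)+\dots+V(a_s,y_s)$ is direct and is a complement of $V(\infty,M-Y)$. This is clear for $s=1$. If it holds for $s$, then $W$ has a basis $f_l=t^l+(\text{terms of degree}<M-Y)$, for $M-Y\leq l<M$. Replacing the $a_i$ by $\tau a_i$ gives a space $W_\tau$ with basis $\tau^lf_l(t/\tau)$. This basis is polynomial in $\tau$, and specializes at $\tau=0$ to a basis of $V(0,Y)$. By the case of three points, $W_\tau$, $V(1,y_{s+1})$ and $V(\infty,M-Y-y_{s+1})$ are in direct sum for all but finitely many $\tau$.
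\end{proof}

\begin{lemma}\label{lem:nonsq}
Let $q$ be a non-square, let $\theta=b/\sqrt p$ with an integer $1\leq b\leq p$, and let $\Delta\geq0$. If $\sum_i(\theta-\lambda_i)_+\leq\theta+\Delta$, then $S_q(\lambda)\geq\theta-\Delta$.
\end{lemma}

\begin{proof}
We may assume $\Delta<\theta$. For large $e$, put $R=p^e\sqrt p$, $Q=R\sqrt q$, $M=R\theta=bp^e$ and $b_i=\min(M,\lfloor R\lambda_i\rfloor)$. There are integers $b_i\leq b_i'\leq M$ with $\sum(M-b_i')\leq M$ and $s=\sum(b_i'-b_i)\leq R\Delta+d$. By Lemma~\ref{lem:free}, $(b_i')$ is $M$-free. Multiplying a relation by $\prod(t-a_i)^{b_i'-b_i}$, we see that $(b_i)$ is $(M-s)$-free. So $S_q(\lambda)\geq\theta-\Delta-d/R$, and we let $e\to\infty$.
\end{proof}

\begin{lemma}\label{lem:sq}
Let $r\geq1$ be an integer, and let $1<\lambda\leq\theta<2$ and $\lambda_0$ satisfy $r(\theta-\lambda)<\min(\lambda_0,\theta-1)$. If $q$ is a square and $p$ is large in terms of these data, then $S_q(\lambda_0,\lambda,\dots,\lambda)\geq\theta$, where $\lambda$ is repeated $r$ times.
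\end{lemma}

\begin{proof}
Put $Q=p\sqrt q$, $M=\lceil\theta p\rceil$, $b=\lfloor\lambda p\rfloor\geq p$ and $b_0=r(M-b)$. For large $p$ we have $b_0\leq\lambda_0p$ and $b_0\leq M-p\leq p$. By Lemma~\ref{lem:free}, $(b_0,b-p,\dots,b-p)$ is $(M-p)$-free, say for the points $0,a_1,\dots,a_r$. Suppose that $t^{b_0}$ divides $\sum(t-a_i)^bf_i$, with $\deg f_i<M-b$. As $(t-a_i)^p\equiv(-a_i)^p$ modulo $t^{b_0}$, it also divides $\sum(-a_i)^p(t-a_i)^{b-p}f_i$, whose terms have degree less than $M-p$. Hence all the $f_i$ vanish, and $(b_0,b,\dots,b)$ is $M$-free.
\end{proof}

\subsection{Choice of the tree}

Call a weighted tree \emph{$\theta$-balanced} if $\sum_i(\theta-\lambda_i(v))_+\leq\theta$ at every vertex. It is then $\theta'$-balanced for all $0<\theta'\leq\theta$. Ihara's bound corresponds to the path with two edges, which is $\sqrt2$-balanced and has $E=2k-2$. Large trivalent trees do almost as well with one edge fewer.

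\begin{lemma}\label{lem:ball}
For $1<\theta<\sqrt2$, there is a $\theta$-balanced weighted tree whose vertices all have degree $1$ or $3$. It satisfies $E=2k-3$.
\end{lemma}

\begin{proof}
Put $x_1=\theta$, and $x_{u+1}=2\theta-2/x_u$ as long as $x_u>3/(2\theta)$. These numbers are positive. Since $x+2/x\geq2\sqrt2$, they decrease by at least $2(\sqrt2-\theta)$ at each step, so the sequence ends with some $x_R\leq3/(2\theta)$. Take the ball of radius $R$ around a vertex of the $3$-regular tree, and give weight $x_1\cdots x_u$ to the vertices at distance $R-u$ from the centre. At a leaf, $\lambda(v)=(\theta,0)$. For $0<u<R$, the vector $\lambda(v)=(x_{u+1},1/x_u,1/x_u)$ has sum $2\theta$ and coordinates at most $\theta$. At the centre, the three coordinates are at least $2\theta/3$. So the tree is $\theta$-balanced. The relation $E=2k-3$ follows by counting degrees.
\end{proof}

We can now state the main result. We write $\|x\|$ for the distance from $x$ to the nearest integer.

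\begin{theorem}\label{thm:main}
\begin{enumerate}
\item[(i)] For every $\eps>0$, there are $\delta>0$ and $C$ such that, for every non-square $q\geq C$ of characteristic $p$ and every $g\geq q^{1-\delta}$,
\[
N_q(g)\leq(1+\eps)\left(1-\frac{\|\sqrt{2p}\,\|}{\sqrt{2p}}\right)^{-1}g\sqrt{2q}.
\]
\item[(ii)] For every $\gamma>1$, there are $\eta>0$ and $C$ such that, for every $q\geq C$ which is not an odd power of $2$ and every $g\geq q^\gamma$,
\[
N_q(g)\leq\bigl(\sqrt2-\eta\bigr)\,g\sqrt q.
\]
\item[(iii)] When $q\to\infty$ through odd powers of $2$, we have $N_q(g)\sim g\sqrt{2q}$, uniformly for the genera $g=(2^u-1)\sqrt{q/2}$, $u\in\N$, that lie in the Ihara range.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Choose $\theta<\sqrt2$ close to $\sqrt2$, and take the tree of Lemma~\ref{lem:ball}. Let $b$ be the integer nearest to $\sqrt{2p}$, so that $1\leq b\leq p$, and put $\theta'=b/\sqrt p$.

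If $\theta'\leq\theta$, the tree is $\theta'$-balanced, and Lemma~\ref{lem:nonsq} gives $S_q(\lambda(v))\geq\theta'$. If $\theta'>\theta$, then $\sum(\theta'-\lambda_i(v))_+\leq\theta'+2(\theta'-\theta)$, because $\lambda(v)$ has at most three coordinates. The same lemma then gives $S_q(\lambda(v))\geq2\theta-\theta'$. In both cases,
\[
S_q(\lambda(v))\geq\theta-|\theta-\theta'|\geq\sqrt2\left(1-\frac{\|\sqrt{2p}\,\|}{\sqrt{2p}}\right)-2(\sqrt2-\theta).
\]
The first term on the right exceeds $1.05$ for every $p$, and the second is as small as we wish. Since $E/(2k-2)=1-1/(2k-2)$, Theorem~\ref{thm:tree} gives the result with $\delta=1/(2k)$.

(ii) This is the case $n=2$ of Theorem~\ref{thm:higher}, which is proved below for all orders at once.

(iii) For $p=2$ we have $\|\sqrt{2p}\,\|=0$. Combine (i) with Lemma~\ref{lem:DL}(c).
\end{proof}

\subsection{Comparison with previous bounds}

\subsubsection{Genus proportional to $q$}
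Let $q\to\infty$ through odd powers of $2$, or through non-squares with $p\to\infty$, and let $g\sim cq$ with $c\geq1/2$. Theorem~\ref{thm:main}(i) replaces the constant $\sqrt{2+1/c}$ of \eqref{eq:lead} by $\sqrt2$. At the lower end of the Ihara range, the constant drops from $2$ to $\sqrt2$. For the sequence $g=4q$ examined in \cite{HMP}, Ihara's bound is equivalent to $6q^{3/2}$, and \eqref{eq:HMP} gains at most about $\sqrt q/3$. Here the gain is $(6-4\sqrt2-o(1))\,q^{3/2}$, which exceeds $0.34\,q^{3/2}$ for large $q$.

\subsubsection{Genus a power of $q$}
In large characteristic, the constant in Theorem~\ref{thm:main}(ii) is easy to make explicit. Attach $r\geq2$ paths of length $2$ and one further leaf to a central vertex, so that $E/(2k-2)=1+1/(2r)$. For $\sqrt2<\theta<\theta_3$, give each path the weights $1$, $\theta$, $\theta^2-1$, from its end to the centre, and give the further leaf the weight $(\theta^2-1)/\theta$. Away from the centre, $S_q(\lambda(v))=\theta$ by \eqref{eq:two}. At the centre, $\lambda(v)=(1/\theta,\lambda,\dots,\lambda)$ with $\lambda=\theta/(\theta^2-1)$.

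The tree is $\theta$-balanced when $r(\theta-\lambda)=1/\theta$. For non-square $q$, Lemma~\ref{lem:nonsq} with $b=\lfloor\theta\sqrt p\rfloor$ and Theorem~\ref{thm:tree} therefore give, as $p\to\infty$,
\[
N_q(g)\leq\Bigl(\sqrt{4r+2-2\sqrt{4r^2+1}}+o(1)\Bigr)g\sqrt q\qquad\text{for } g\geq q^\gamma,\quad\gamma>1+\frac1{2r}.
\]
For square $q$, Lemma~\ref{lem:sq} allows any $\theta$ in the above interval with $r(\theta-\lambda)<\theta-1$. Finally, four paths of length $2$ without the further leaf form a $\sqrt{7/3}$-balanced tree with $E/(2k-2)=4/3$. Table~\ref{tab} lists the resulting constants, rounded up.

\begin{table}[h]
\begin{tabular}{lccccc}
\toprule
$\gamma$ greater than & $11/10$ & $9/8$ & $7/6$ & $5/4$ & $4/3$\\
\midrule
$q$ non-square & $1.379$ & $1.370$ & $1.355$ & $1.325$ & $1.310$\\
$q$ square & $1.392$ & $1.386$ & $1.375$ & $1.351$ & $1.351$\\
\bottomrule
\end{tabular}
\medskip
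\caption{Upper bounds for $N_q(g)/(g\sqrt q)$ when $g\geq q^\gamma$ and $p$ is large in terms of $\gamma$. The leading constant in \eqref{eq:HMP} is $1.414\ldots$}\label{tab}
\end{table}

\section{Weil-Oesterl\'e bounds of every order}\label{sec:higher}

\subsection{The three exceptions}

Lemmas~\ref{lem:nonsq} and~\ref{lem:sq} will deal with large characteristic. For a fixed characteristic we use the irrationality given by Lemma~\ref{lem:DL}(a).

\begin{lemma}\label{lem:irr}
Fix a prime $p$, an integer $r\geq1$ and a real number $1\leq\theta<2$. There is $\eta>0$ such that
\[
S_q\bigl(\tfrac12,\theta-\eta,\dots,\theta-\eta\bigr)\geq\theta+\eta
\]
for every power $q$ of $p$ with $\theta/\sqrt q$ irrational. Here $\theta-\eta$ is repeated $r$ times.
\end{lemma}

\begin{proof}
Put $\xi=\theta$ if $q$ is a square, and $\xi=\theta/\sqrt p$ otherwise. This number is irrational, so it has infinitely many nonzero digits in base $p$. Choose $r$ of them, in places $p^{-u_1},\dots,p^{-u_r}\leq\xi/8$, and let $e=\max u_s$. Put
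\[
R=p^e\xi/\theta,\qquad Q=R\sqrt q,\qquad b=\lfloor R\theta\rfloor,\qquad b_0=\lfloor R/2\rfloor.
\]
Then $Q$ is a power of $p$. The integers $l_s=p^{e-u_s}$ are less than $R/4$, hence less than $b_0$, and $\binom b{l_s}$ is prime to $p$ by Lucas's theorem. The determinant of the coefficients of the $t^{l_s}$ in $(t-a_1)^b,\dots,(t-a_r)^b$ is thus a nonzero polynomial in the $a_i$. For suitable distinct nonzero $a_i$, these $r$ powers are therefore linearly independent modulo $t^{b_0}$. This means that $(b_0,b,\dots,b)$ is $(b+1)$-free.

As $b<R\theta<b+1$, we can choose $\eta>0$ with $b\leq R(\theta-\eta)$ and $R(\theta+\eta)\leq b+1$. This choice depends on $q$ only through $\xi$, which takes at most two values.
\end{proof}

\begin{theorem}\label{thm:higher}
Let $n\geq1$ and $\gamma>n/2$. There are $\eta>0$ and $C$ such that
\[
N_q(g)\leq(\kappa_n-\eta)\,g\sqrt q
\]
whenever $q\geq C$, $g\geq q^\gamma$ and $(q,n)$ is not exceptional. If $\gamma<(n+1)/2$, no such inequality holds in any of the three exceptional families.
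\end{theorem}

\begin{proof}
The last assertion follows from Lemma~\ref{lem:DL}(b), applied with a slightly larger $\gamma$. For the first, choose $r\geq2$ with $n/2+1/(2r)<\gamma$. We claim that for some $\eta_1>0$, and every $q$ with $(q,n)$ not exceptional,
\begin{equation}\label{eq:centre}
S_q\bigl(\tfrac12,\theta_n-\eta_1,\dots,\theta_n-\eta_1\bigr)\geq\theta_n+\eta_1,
\end{equation}
with $r$ equal coordinates. Start with any $\eta_1\leq1/(6r)$ such that $\theta_n+2\eta_1<2$.

$\bullet$ If $q$ is not a square and $p$ is large, there is $\theta=b/\sqrt p$ in $[\theta_n+\eta_1,\theta_n+2\eta_1]$ with $1\leq b\leq p$. Since $\theta-\frac12+3r\eta_1\leq\theta$, Lemma~\ref{lem:nonsq} gives \eqref{eq:centre}.

$\bullet$ If $q$ is a square, then $n\geq2$ and $\theta_n\geq\sqrt2$. Since $2r\eta_1\leq\frac13<\sqrt2-1$, Lemma~\ref{lem:sq} gives \eqref{eq:centre} for large $p$.

$\bullet$ Finitely many primes $p$ remain. For each of them, Lemmas~\ref{lem:DL}(a) and~\ref{lem:irr} give \eqref{eq:centre} with some other positive $\eta_1$.

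As \eqref{eq:centre} is preserved when $\eta_1$ decreases, the claim follows.

Now attach $r$ paths of length $n$ and one further leaf to a central vertex. This tree has $k=r+1$ and $E=rn+1$, so $E/(2k-2)<\gamma$. Let $0<\varphi<\pi/(n+2)$ and $\theta=2\cos\varphi$, so that $\theta_n<\theta<2$. On each path, give the weight $\sin((u+1)\varphi)$ to the vertex at distance $u$ from the end, for $0\leq u\leq n$. Give the further leaf the weight $\sin((n+1)\varphi)/\theta$.

Away from the centre, $\lambda(v)$ has two coordinates of sum $\theta$, so $S_q(\lambda(v))=\theta$ by \eqref{eq:two}. At the centre,
\[
\lambda(v)=\Bigl(\frac1\theta,\lambda,\dots,\lambda\Bigr),\qquad\lambda=\frac{\sin(n\varphi)}{\sin((n+1)\varphi)}.
\]
We have $1/\theta>1/2$, and both $\lambda$ and $\theta$ tend to $\theta_n$ as $\varphi\to\pi/(n+2)$. Fix $\varphi$ such that $\lambda\geq\theta_n-\eta_1$ and $\theta\leq\theta_n+\eta_1$. By \eqref{eq:centre}, $S_q(\lambda(v))\geq\theta$ at the centre as well. Since $2/\theta<\kappa_n$, Theorem~\ref{thm:tree} completes the proof.
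\end{proof}

The case $n=1$ improves on the Weil-Serre bound. In particular, for non-square $q$, a curve with $q+1+g\lfloor2\sqrt q\rfloor$ rational points has genus at most $q^{1/2+o(1)}$, whereas Ihara's bound only gives $g\leq(\frac12+o(1))q$.

\subsection{What remains open}\label{sec:limits}

We have not tried to compute the constants $C$, and we claim no new record for small fields. The results also say nothing about $\limsup_g N_q(g)/g$ for fixed $q$.

For $q$ other than an odd power of $2$, one would like to gain a fixed factor over Ihara's bound uniformly on $q\leq g\leq g_3$. We do not obtain this. When $g=q^{1+o(1)}$, Theorem~\ref{thm:main} lowers the leading term \eqref{eq:lead} only for non-square $q$ and bounded $g/q$, and for a fixed odd $p$ the admissible bound on $g/q$ depends on $p$.

A better choice of tree cannot give such a uniform gain. Under the hypothesis of Theorem~\ref{thm:tree}, the tree is $\theta$-balanced by \eqref{eq:dim}. So the sum of $(1-\rho_w/(\theta\rho_v))_+$ over the neighbours $w$ of $v$ vanishes at the leaves, and is at most $1$ at the $E+1-k$ other vertices. The two ends of an edge contribute together at least $1-\theta^{-2}$. Hence $\theta^2\leq E/(k-1)$, and for $g=q^\gamma$ Theorem~\ref{thm:tree} yields no constant below $\sqrt{2/\gamma}$. Theorem~\ref{thm:main}(i) reaches this limit at $\gamma=1$, for $p=2$ and for $p\to\infty$. The true size of $N_q(g)$ in the Ihara range over prime fields is still unknown.

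\end{document}
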